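# Heesch numbers of fat tiles are bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heesch's problem asks whether a planar disc that can be surrounded by sufficiently many layers of its copies must tile the plane. We prove that it must, once the number of layers exceeds a bound depending only on the ratio diameter²/area. The number of sides and the fine structure of the boundary play no role. More generally, for all $k$ and $D$ there is an $H$ such that any $k$ discs admitting $H$ layers, with at most $D$ neighbours per tile, tile the plane. It follows that tiling by a bounded number of fat polygons of comparable size is decidable in polynomial time. We also show that, in the absence of fault lines, such tile sets have only finitely many combinatorial types. In particular, there are only finitely many families of fault-free aperiodic monotiles of any given fatness.

## 1. Introduction

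A *prototile* is a closed topological disc in the plane whose boundary consists of finitely many $C^2$ arcs, with all interior angles in $(0,2\pi)$. Every simple polygon qualifies. A *protoset* $\mathcal P$ is a finite set of prototiles. Its *eccentricity* is
$$\frac{\max_{P\in\mathcal P}(\operatorname{diam}P)^2}{\min_{P\in\mathcal P}\operatorname{area}P}.$$
A *tile* is a prototile placed by an orientation-preserving isometry. To allow reflections, add the mirror images to $\mathcal P$. All results below therefore hold both with and without reflections.

A *patch* is a finite set of tiles with disjoint interiors. Two tiles are *neighbours* if they meet. A patch has *depth $h$ and valence at most $D$* if, for some central tile, every tile at neighbour-distance less than $h$ from it lies in the interior of the patch and has at most $D$ neighbours. The *Heesch number* of a shape is the supremum of the depths of its patches. We allow holes, so our upper bounds also hold for the stricter definitions in the literature.

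### Previous results

Heesch's problem [15] asks whether finite Heesch numbers are bounded. The largest known value in the plane is 6, due to Bašić [3]; see [16, 18] for other examples and for computer searches. Finite Heesch numbers are unbounded for sets of several tiles [2, 5], and for a single tile in dimension three [4].

A bound would make tileability decidable. Tileability is undecidable for general protosets (Berger [7]), for three polygons (Demaine and Langerman [10]; see Stade [22] for two), and for one polycube in space [11]. It is decidable for translates of one polyomino [6, 8], and Rao's computer search [19] completes the list of convex polygons that tile. For congruent copies of one planar shape the problem is open [4, 11]. To my knowledge, no upper bound on Heesch numbers was known for discs with unrestricted boundary shapes, even for discs close to a square.

The Hat of Smith, Myers, Kaplan and Goodman-Strauss [21] showed that one disc can force aperiodicity. It belongs to a continuum of such discs. Baake, Gähler and Sadun [1] showed that this continuum is essentially a single dynamical system, and asked what other monotile families exist. Both their question and Heesch's concern how much complexity one disc can encode.

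### New results

**Theorem 1.** *For all $k$ and $D$ there is a number $H(k,D)$ with the following property. If a protoset with at most $k$ prototiles admits a patch of depth $H(k,D)$ and valence at most $D$, then it tiles the plane.*

Let $\Delta$ be the largest diameter of a prototile. The neighbours of a tile lie in a disc of radius $2\Delta$, so eccentricity at most $E$ implies valence at most $4\pi E$. This gives the first corollary.

**Corollary 2.** *For every $E$, the finite Heesch numbers of prototiles with $\operatorname{diam}^2/\operatorname{area}\le E$ are bounded.*

**Corollary 3.** *Fix $k$ and $E$. There is a polynomial-time algorithm that decides whether a given set of at most $k$ simple polygons, with rational vertices and eccentricity at most $E$, tiles the plane.*

The *skeleton* of a tiling is the union of the tile boundaries. An *$m$-fault* is a non-backtracking path $\gamma:\mathbb R\to\mathbb R^2$ in the skeleton, parametrised by arclength, such that:

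- $\gamma(t+p)=g\gamma(t)$ for some $p>0$ and some translation or rotation $g$;
- $\gamma|_{[0,mp]}$ is congruent to an arc on the boundary of a prototile.

For polygons with fewer than $m-1$ corners, an $m$-fault is simply a straight line.

A *vertex star* is the cyclic list of prototile boundary points placed at a point where at least three tiles meet. Two protosets are *combinatorially equivalent* if their tilings, up to orientation-preserving congruence, correspond bijectively through isomorphisms of cell complexes that match the orientation-preserving symmetry groups.

**Theorem 4.** *Fix $k,D,m$. Consider the protosets with at most $k$ prototiles all of whose tilings have valence at most $D$ and contain no $m$-fault. The number of vertex stars occurring in the tilings of such a protoset is bounded in terms of $k,D,m$. These protosets fall into finitely many combinatorial equivalence classes.*

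So among shapes of bounded eccentricity without $m$-faults, there are finitely many classes of aperiodic monotiles. Those shapes that tile periodically have bounded isohedral number. The Hat satisfies the hypothesis with $m=15$: its tilings are aligned with a grid [21], so they contain no straight line along which to slide.

**Scope.** No hypothesis of Theorem 1 can simply be dropped.

- The bound must depend on $k$, by [7].
- It must depend on $D$, already for three polygons, by [10].
- It fails for disconnected tiles. Bašić [4] shows that $\{0,2n-1,2n+1,4n\}$ does not tile $\mathbb Z$ but packs an interval of length about $4n^2$ without gaps. Four keyed unit squares in these positions have bounded valence and arbitrarily large finite Heesch number.

Heesch's problem for arbitrarily thin single tiles is not settled here. Theorem 1 shows that any sequence of counterexamples needs tiles with unboundedly many neighbours. Our constants come from compactness and are not explicit.

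### Method

We take an ultraproduct of supposed counterexamples. In the resulting infinite tiling, tiles meet in only finitely many ways, except that they may slide along periodic curves (Section 3). We cut the tiling open along these curves. What remains is described by finitely many pieces and infinitely many linear equations between their lengths. Finitely many of the equations imply the rest, so the description is valid for one of the original protosets (Section 5). Closing the cuts gives a tiling by that protoset (Section 4).

The idea that sliding is the only source of infinite local complexity is due to Kenyon [17], for a fixed protoset. The work here lies in making it uniform over all protosets. Carrying a tiling over to new edge shapes is in the spirit of [1, 9].

## 2. Words and limit tilings

### Words

A *word* is an oriented, piecewise $C^2$ curve without cusps, parametrised by arclength on a compact interval, up to orientation-preserving isometry. We identify it with its curvature measure on the interior of the interval. This measure has an atom $\pi-\theta$ at a corner with angle $\theta$ on the left. We write $|w|$ for the length. The *reverse* of $w$ is the same curve traversed backwards.

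A *pattern* is a periodic curvature measure on $\mathbb R$. Its *period* is its least positive period, or $0$ if the curvature is constant. Distinct shifts of a pattern count as distinct patterns. A word *follows* a pattern on an interval if the two agree on its interior.

**Lemma 5** (Fine and Wilf [13]). *Patterns with periods $p,q$ that agree on an open interval of length greater than $p+q$ are equal.*

*Proof.* Call them $f,g$. A zero period may be replaced by a small positive one. The measure $g(\cdot+p)-g$ is $q$-periodic and vanishes on an interval longer than $q$, so it is zero. Hence $f-g$ is $p$-periodic. It vanishes on an interval longer than $p$, so it is zero too. ∎

### Ultraproducts

Fix a non-principal ultrafilter on $\mathbb N$. "For almost all $n$" refers to this ultrafilter. A *limit* number, word, pattern or patch is a sequence of ordinary ones, up to equality for almost all $n$. By Łoś's theorem, a first-order statement holds for limit objects exactly when it holds for almost all their components. In particular, Lemma 5 holds for limit patterns.

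"Finite" and "integer" always have their ordinary meanings. For limit numbers $a,b\ge0$, write $a=O(b)$ if $a\le Cb$ for some integer $C$. Write $a\ll b$ if $Ca<b$ for every integer $C$.

A limit word $w$ is *repetitive* if it follows a pattern of period $\ll|w|$. By Lemma 5 this pattern is unique. Otherwise $w$ is *rigid*.

Each repetitive subinterval of a limit word extends to a maximal interval on which the word follows the same pattern. We call this its *run*. By Lemma 5, the overlap of two distinct runs is at most the sum of their periods.

**Lemma 6.** *In any limit word, only finitely many occurrences of a rigid word $u$ meet a given interval of length $O(|u|)$.*

*Proof.* Otherwise, for each integer $r\ge3$, two occurrences start less than $|u|/r$ apart. Then $u$ follows a pattern of period less than $|u|/r$. By Lemma 5 this pattern does not depend on $r$, so $u$ is repetitive. ∎

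### Limit tilings

Let $\mathcal P_n$ be protosets with at most $k$ prototiles. Choose a base point on the boundary of each prototile. Parametrise that boundary counterclockwise by an interval that starts and ends at the base point.

Take patches of $\mathcal P_n$ with valence at most $D$ and depth tending to infinity. In their ultraproduct, keep the tiles at finite neighbour-distance from the centre. A *limit tiling* $\mathcal T$ for $(\mathcal P_n)$ is such a family of tiles, or a disjoint union of such families. Each of its tiles is completely surrounded and has at most $D$ neighbours.

A *vertex* is a point that lies in at least three tiles or is the base point of a tile. Three discs with disjoint interiors have at most two common points, because $K_{3,3}$ is not planar. So each tile carries at most
$$D(D-1)+(D+1)=D^2+1=:d$$
vertices. They divide its parameter interval into at most $d$ *sides*. Each side $e$ coincides with a side $e'$ of one other tile, traversed backwards. The pair $\{e,e'\}$ is an *edge*. We use the following maximality property.

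**(M)** *The match between the word of $e$ and the reversed word of $e'$ cannot be extended to larger subintervals of the two parameter intervals.*

Indeed, suppose it extended past an endpoint $v$. Then $v$ would be the base point of neither tile. The two angles at $v$ would sum to $2\pi$, so no third tile would contain $v$. Thus $v$ would not be a vertex.

## 3. The structure of a limit tiling

A *span* is a non-empty set of sides of one tile, called its *members*. Its *arc* is the smallest parameter interval containing them, and its *word* is the word of that arc. Its *gaps* are the closed intervals, possibly single points, between consecutive members.

**Proposition 7.** *The sides of a limit tiling can be partitioned into spans so that the following hold.*

- **(S1)** *For two spans on the same tile, either the arcs have disjoint interiors or one arc lies in a gap of the other span.*
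- **(S2)** *The arc of each span with several members follows a pattern $f$ of some period $p$, and each member is longer than $2p$. The tile boundary follows $f$ along an interval of length $\gg p$.*
- **(S3)** *The spans have only finitely many words and end angles. Only finitely many patterns $f(x+\cdot)$ occur, where $f$ is as in (S2) and $x$ is an endpoint of a member of that span.*

*Proof.* We construct the spans in finitely many steps.

At each stage some sides are *settled*. These are partitioned into spans satisfying (S1)–(S3). The other sides are partitioned into *blocks*, each consisting of consecutive sides in the parameter interval of one tile.

Some runs of the word of each block are *marked*. Every marked run is the run of a repetitive side of that block, so a block has no more marked runs than sides. The *type* of a block consists of its word, its end angles, its marked runs and its number of sides. We maintain two conditions.

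- **(I1)** There are finitely many types.
- **(I2)** There is a finite set $\mathcal L$ of rigid words that contains the word of every unsettled side $e$ for which $e'$ is settled.

Initially each tile boundary is one block, with no marked runs.

Suppose $e$ and $e'$ lie in blocks of types $U$ and $U'$. In the coordinates of these types, their identification has the form $t\mapsto c-t$. Call $c$ the *alignment*. By (M), the position of $e$ in $U$ is determined by $U$, $U'$, $c$ and one interior point of $e$.

The marked runs of a type leave at most $d+1$ intervals uncovered. Let $\mu$ be the largest number among the lengths of these intervals and the periods of the marked runs, over all types. There are two cases.

**Case A: $\mu=O(p)$, where $p$ is the largest period of a marked run.** This includes $\mu=p=0$.

Call the marked runs of period $p$ *active*. Choose an integer $C\ge2$ such that:

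(a) every word in $\mathcal L$ that follows a pattern of period $p$ has length at most $Cp$;

(b) every interval longer than $Cp$ in a block overlaps some marked run in length greater than $2p$.

Condition (a) can be met because $\mathcal L$ is a finite set of rigid words. Condition (b) holds once $Cp\ge(d+1)\mu+2dp$.

Let $\rho$ be an active run of a block, and let $e$ be a side of that block with $|e\cap\rho|>Cp$. If $e'$ is unsettled, apply (b) and Lemma 5. The image of $e\cap\rho$ then overlaps an active run $\rho'$ whose pattern, under the alignment, is the reverse of the pattern of $\rho$. There are two possibilities for $e$.

*The side $e$ protrudes from $\rho$.* Then an endpoint $z$ of $\rho$ is interior to $e$. If $e'$ is settled, (I2) and Lemma 6 leave finitely many positions for $e$. Otherwise $z$ corresponds to an endpoint of $\rho'$, because $e$ and $e'$ stop following the pattern at corresponding points. This leaves finitely many alignments, and again finitely many positions.

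*The side $e$ lies in $\rho$.* Call such a side *long*. By (a), $e'$ is unsettled. It follows the pattern of $\rho'$, so it lies in $\rho'$ and is long too. By (M), $e=\rho\cap(c-\rho')$. If $p>0$, the two patterns determine $c$ modulo $p$. So the endpoints of long sides lie in finitely many classes modulo $p$.

Every active run contains a long side, since it is the run of a repetitive side. In every block and for every active run $\rho$, settle the long sides in $\rho$ and make them one span.

Property (S2) is clear. Distinct active runs overlap by at most $2p$, which is less than the length of a long side. So the new arcs have disjoint interiors. Each lies within a block, so (S1) is preserved. Sides are settled in opposite pairs, so (I2) is preserved.

Consider the part of $\rho$ before its first long side. Every side overlapping this part either overlaps it in length at most $Cp$, or protrudes and has one of finitely many positions. So the first long side starts within $dCp$ of one of finitely many points. If $p>0$, it also starts in one of finitely many classes modulo $p$. Whether or not $p=0$, its starting point therefore has finitely many possible positions. The same holds for the end of the last long side.

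Each gap has length at most $dCp$. If $p>0$, its endpoints lie in finitely many classes modulo $p$. So the gaps have finitely many words and end angles.

This proves (S3). It also proves (I1), if we replace each affected block by its maximal sequences of unsettled sides, with no marked runs. Every type with an active run has been replaced by finitely many types with fewer sides.

**Case B: $\mu>0$ and every marked run has period $\ll\mu$.**

Choose a type $U$ with an uncovered interval of length $\mu$. Cut that interval into $2d$ parts of length $\lambda=\mu/(2d)$. In each block of type $U$, some side $e$ contains one of these parts, $J$. Choose such a pair $(e,J)$ in each of these blocks.

*Suppose $e$ is repetitive.* Let $\rho$ be its run, of period $q$. It contains $J$, so it is unmarked. It overlaps each marked run by at most $q+\mu$, so
$$|\rho|\le d(q+\mu)+(d+1)\mu .$$
Since $q\ll|\rho|$, we get $|\rho|=O(\mu)$ and hence $q\ll\lambda$. Thus $J$ is repetitive and $\rho$ is its run. This leaves finitely many possibilities for $\rho$. Mark it.

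*Suppose $e$ is rigid.* We claim that $e$ has finitely many possible positions in $U$. If $e'$ is settled, this follows from (I2) and Lemma 6.

Otherwise let $e'$ lie in a block of type $U'$, and let $J'$ be the image of $J$. Let $K'$ be the union of the uncovered intervals of $U'$ and the endpoints of its marked runs. It is a finite union of intervals of length $O(\lambda)$. Either $J'$ meets $K'$, or $J'$ lies in a marked run.

- If $J$ is rigid, then $J'$ cannot lie in a marked run, because marked periods are $\ll\lambda$. By Lemma 6 there are finitely many positions for $J'$, and hence finitely many alignments.

- If $J$ is repetitive, let $\rho,\rho'$ be the runs of $J,J'$. There are finitely many possibilities for $\rho'$. Indeed, if $J'$ lies in a marked run, that run is $\rho'$ by Lemma 5. Otherwise $J'$ meets $K'$, and two positions of $J'$ less than $\lambda/2$ apart give the same run. Since $e$ is rigid and contains $J$, it protrudes from $\rho$. As in Case A, an endpoint of $\rho$ then corresponds to an endpoint of $\rho'$. So there are finitely many alignments.

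This proves the claim. Settle $e$ as a one-member span and add its reversed word to $\mathcal L$. Replace its block by the at most two remaining pieces, with no marked runs.

All the conditions are preserved. The type $U$ has been replaced by finitely many types. Each has fewer sides, or has the same number of sides and one more marked run.

**Termination.** Give a type with $m$ sides and $a$ marked runs the weight $(m,m-a)$, ordered lexicographically. Each step replaces one or more types by finitely many types of smaller weight. The multiset order is well founded [12], so the process stops. It can stop only when no blocks remain. ∎

## 4. Gluing and zipping

All objects in this section are ordinary ones, and $\mathcal P$ is a fixed protoset.

**Lemma 8.** *Let $M$ be a connected oriented surface without boundary, locally isometric to the plane. Suppose it is obtained by gluing copies of prototiles along boundary arcs, with finitely many arcs on each copy and finitely many copies at each point. Then $M$ is complete. Its universal cover is therefore the Euclidean plane, tiled by $\mathcal P$.*

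*Proof.* Let $\Sigma\subset M$ be the union of the tile boundaries. It is a locally finite graph. Let $\alpha\in(0,\pi]$ be a lower bound for the prototile angles. Choose $\delta>0$ so that a boundary path of length less than $\delta$ on a prototile passes at most one corner.

Let $c$ be a simple path in $\Sigma$ of length less than $\delta$ that joins two branch points and contains $b$ branch points. At least $b$ other branches of $\Sigma$ leave $c$. Going around $c$, between two consecutive such branches we follow the boundary of one tile for a length less than $\delta$. Assign to this stretch the angle at its corner, or $\pi$ if it has none.

The assigned angles sum to $2\pi$. To see this, let $N$ be the number of branch points and bends on $c$. The angles at these points total $2\pi N$. Joining them into stretches subtracts $\pi$ on each side of each of the $N-1$ intervening arcs. It follows that $b\le2\pi/\alpha$.

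By König's lemma, closed balls of radius $\delta/2$ in the path metric of $\Sigma$ are compact. Hence all closed bounded subsets of $\Sigma$ are compact.

Prototiles have no cusps, so a path across a tile can be replaced by a boundary path at most a constant times longer. A path of finite length in $M$ therefore meets $\Sigma$ in a bounded set, and so stays in a compact subset of $M$. Thus $M$ is complete. The last assertion is the Killing–Hopf theorem. ∎

A *ribbon graph* is a graph of finite degrees with a cyclic order of the edge-ends at each vertex. A *sector* lies between two consecutive edge-ends. Each edge has two *flanks*. The flanks link up through the sectors into *face boundaries*, which are circles or lines, oriented with the face on the left.

A *slit diagram* over $\mathcal P$ is a non-empty ribbon graph $G$ with the following data. Each flank carries a word, and the two flanks of an edge carry reverse words. Each sector carries an angle in $[0,2\pi)$. Sectors of angle $0$ are called *tips*. We require:

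- **(Z1)** Only finitely many words and angles occur. The angles at each vertex sum to $2\pi$.
- **(Z2)** Each face is either a *tile face*, whose words and angles spell the boundary of a prototile, or a *slit face*.
- **(Z3)** The disjoint union of the slit face boundaries has an involution $\tau$, locally of the form $t\mapsto c-t$, whose fixed points are exactly the tips. It takes each tip-free arc to an arc with the reverse word.
- **(Z4)** At each vertex, no two tips are adjacent, and no two sectors of slit faces have angles summing to $2\pi$.

**Proposition 9.** *If there is a slit diagram over $\mathcal P$, then $\mathcal P$ tiles the plane. Moreover, every tip-free path along a slit face is congruent to a path in the skeleton of a tiling by $\mathcal P$.*

*Proof.* We close all slits at once. The main point is to exclude infinitely many slits lying against one another.

Let $X$ be the disjoint union of all face boundaries. For $x\in X$, let $\theta(x)$ be the angle of the face at $x$, and write $x+t$ for motion along the boundary. Let $\alpha$ be the least positive value of $\theta$. Call $x$ *special* if it lies over a vertex or $\theta(x)\ne\pi$. By (Z1), consecutive special points are at least some $\delta>0$ apart.

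Form an auxiliary graph $\Gamma$. Its nodes are all the points of $G$, including interior points of edges. Each pair $\{x,\tau x\}$ with $x\neq\tau x$ is a link, joining the nodes under $x$ and $\tau x$. The angles over a node sum to $2\pi$, and so do the two angles of a link. This gives the following count.

**(∗)** *In a finite connected subgraph of $\Gamma$ with $N$ nodes and $L$ links, the points over these nodes that are not used by these links have total angle $2\pi(N-L)$.*

**Step 1: there is no infinite stack.** An *infinite stack* is a sequence of interior points of edges, with points $x_i,y_i\in X$ over the $i$th one, such that $\tau y_i=x_{i+1}$ for all $i\ge1$.

Suppose one exists. Let $t_i>0$ be the first time at which $x_i+t$ and $y_i-t$ reach a vertex. The $t_i$ are bounded. Put $t_0=\max(0,\liminf t_i-\delta/4)$. Discard finitely many terms, and replace $x_i,y_i$ by $x_i+t_0,\ y_i-t_0$. We obtain a stack in which $t_i\le\delta/2$ for infinitely many $i$.

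The window $x_i+(0,\delta/2]$ contains at most one special point. Let $a_i$ be its angle, or $\pi$ if there is none. Define $b_i$ in the same way from $y_i-(0,\delta/2]$. By (Z3), $a_{i+1}=2\pi-b_i$ if $b_i>0$, and $a_{i+1}=0$ if $b_i=0$.

By (Z4), $a_1$ and $b_1$ are not both zero, so $a_1$ or $a_2$ is positive. Whenever $a_i>0$, one of the following holds.

- If $t_i>\delta/2$, then $a_i+b_i=2\pi$, so $a_{i+1}=a_i$.
- If $t_i\le\delta/2$ and $b_i>0$, then $a_i,b_i$ are the angles of two slit sectors at one vertex. By (Z4), $a_{i+1}-a_i=2\pi-a_i-b_i\ge\alpha$.
- If $b_i=0$, then $a_i,0,b_{i+1}$ are the angles of three consecutive sectors at one vertex. These sectors are distinct, because every vertex has at least two positive angles. By (Z4), $b_{i+1}>0$ and $a_{i+2}-a_i=2\pi-a_i-b_{i+1}\ge\alpha$.

So the positive terms of $(a_i)$ never decrease, and they increase by at least $\alpha$ infinitely often. This contradicts $a_i<2\pi$.

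**Step 2: every component of $\Gamma$ is a finite tree.** By (Z4), a simple path or cycle passing through a vertex of $G$ leaves an unused angle of at least $\alpha$ there.

By (∗), a cycle therefore passes through no vertex. Going around it repeatedly would give an infinite stack.

An infinite component contains an infinite simple path, since $\Gamma$ is locally finite. By (∗), this path passes through only finitely many vertices. Its tail would be an infinite stack.

Both are impossible. It now follows from (∗) that the points of tile faces over each component have total angle exactly $2\pi$.

**Step 3: gluing.** Let $\sigma$ be the cyclic permutation of the points over each node for which $x+t$ and $\sigma x-t$ lie over the same point, for small $t>0$. Extend $\tau$ by the identity on tile faces.

Over a component of $\Gamma$, the transpositions of $\tau$ join the cycles of $\sigma$ along a tree. So $\tau\sigma$ acts there as a single cycle. Let $\sigma_0$ be its first-return map to the points of tile faces.

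Follow the finite chain of maps $\sigma,\tau,\dots,\sigma$ from $x$ to $\sigma_0x$. It shows that, for small $t>0$,
$$\sigma_0(x+t)=\sigma_0x-t,\qquad \sigma_0(\sigma_0x-t)=x+t,$$
and that these two short arcs carry reverse words. By compactness, $\sigma_0$ therefore glues the prototiles of the tile faces to each other along finitely many arcs each.

Around each resulting point there is one cycle of tile sectors, of total angle $2\pi$. So we obtain a surface locally isometric to the plane. Lemma 8, applied to any component, gives a tiling.

Finally, send each point $x$ of a slit face to the point of the surface given by its component of $\Gamma$. The same chains carry short arcs before and after $x$ congruently into tile boundaries. If $x$ is not a tip, delete the link $\{x,\tau x\}$ and apply (∗) to the part containing the node under $x$. It shows that the image path has angle $2\pi-\theta(x)$ on its right. So tip-free paths keep their words, and we may lift them to the plane. ∎

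## 5. Proof of Theorem 1

**Proposition 10.** *If $(\mathcal P_n)$ has a limit tiling, then there is a slit diagram over $\mathcal P_n$ for almost all $n$.*

*Proof.* Let $\mathcal T$ be the limit tiling, with spans as in Proposition 7.

**Faults.** Let $v$ be an endpoint of an edge $\{e,e'\}$. At least one of the spans containing $e$ and $e'$ ends at $v$. Otherwise both have several members. By (S2) and Lemma 5 their patterns match, so the match extends past $v$, contrary to (M).

Call two edges *consecutive* if they contain consecutive members of a span. By the previous paragraph, an edge has at most one consecutive edge at each end. The edges thus form chains, which we call *faults*. A fault is finite, infinite in one or both directions, or cyclic.

**A ribbon graph.** Let $G$ have the same vertices as $\mathcal T$, and one edge for each span, joining the ends of its arc. The *inner* flank of this edge carries the word of the span. The *outer* flank carries the reverse.

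The cyclic order at a vertex $v$ is obtained from that of $\mathcal T$. Replace the end of each edge $\{e,e'\}$ by the ends of those of its two spans that end there. Each inner flank faces the sector of its own tile. If both spans end there, put a tip between their outer flanks. All old sectors keep their angles.

The faces of $G$ are as follows. By (S1), each tile boundary and each gap is a concatenation of the arcs of the maximal spans in it.

- For each tile, the inner flanks of its maximal spans form a face. It spells the boundary of the tile, and we declare it a tile face.

- Travel along a fault in one direction. Take the outer flanks of its spans on the right. Between two successive ones lies a gap of a span on the left. Traverse this gap along the inner flanks of the maximal spans in it. Call the resulting path a *bank*. Each fault has two banks, one for each direction. They meet in a tip at each end of the fault. These are the slit faces.

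In both lists, successive flanks bound a common sector, by the definition of the cyclic orders. Every flank occurs exactly once, so these are all the faces.

By (S3), only finitely many words and angles occur. Indeed, each old sector lies at the end of a span or at a one-point gap.

Condition (Z4) holds. Tips are separated by old sectors. If two angles at $v$ sum to $2\pi$, then only two tiles meet at $v$. So $v$ is the base point of one of them, and that tile's sector belongs to its tile face.

**The banks.** If a fault has one edge, its two banks are single flanks with reverse words.

If it has several edges, each of them has a side in a span with several members. By (S2) and Lemma 5, the patterns of these spans agree on shared edges. So each bank follows a single pattern, and the opposite bank follows the reverse.

Record at each sector of such a bank, including its ends, this pattern with the origin moved to that sector. Every such sector is an endpoint of an edge of the fault, or is reached from one along at most $d$ spans in a gap. By (S3), the recorded patterns form a finite set $\Phi$. They satisfy the following relations.

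1. If a flank with word $w$ starts at a sector with pattern $\varphi$, then $w$ follows $\varphi$ on $[0,|w|]$. The pattern at the next sector is $\varphi(|w|+\cdot)$.
2. At a sector of angle $\theta>0$, the pattern has mass $\pi-\theta$ at $0$.
3. The two patterns at a tip are reverses of each other. Any two patterns on opposite banks are reverses up to a shift.

Finally, the two banks of a finite or cyclic fault have equal length, namely the total length of its edges and gaps. Let $\ell_1,\dots,\ell_r$ be the lengths of the span words. Each such equality is a relation
$$c_1\ell_1+\dots+c_r\ell_r=0,\qquad (c_1,\dots,c_r)\in\mathbb Z^r. \tag{†}$$

**Passing to $\mathcal P_n$.** Keep the graph $G$. Replace each of the finitely many limit words, angles and patterns by its $n$th component.

Vertex degrees are bounded, and each tile face has at most $d$ flanks. So the following amount to finitely many statements about these objects:

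- the ranges of the angles, the angle sums, and (Z4);
- the spelling of the tile faces;
- the reversal of words on the two flanks of an edge and on the two banks of a one-edge fault;
- relations 1–3.

They all hold for almost all $n$.

There may be infinitely many relations (†). Their coefficient vectors generate a subgroup of $\mathbb Z^r$, which is finitely generated. So they too hold simultaneously for almost all $n$.

Fix such an $n$, and define $\tau$ fault by fault. If the fault has an end, pair the points of its two banks that are equally far from the tip. Relation (†) makes this consistent with the other tip, if there is one. If the fault has no end, pair the banks by any direction-reversing isometry that matches their patterns. One exists by relation 3, together with (†) in the cyclic case.

Relations 1–3 give (Z3) for faults with several edges, and it is immediate for one-edge faults. So we have a slit diagram over $\mathcal P_n$. ∎

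The vertices on the two banks of a fault may interleave differently after this replacement. That is harmless, because Proposition 9 places no condition on their order.

*Proof of Theorem 1.* Suppose the theorem fails for some $k,D$. For each $n$, choose a protoset $\mathcal P_n$ with at most $k$ prototiles that does not tile the plane but has a patch of depth $n$ and valence at most $D$. These patches give a limit tiling. By Propositions 10 and 9, almost every $\mathcal P_n$ tiles the plane. This is a contradiction. ∎

*Proof of Corollary 3.* Let $H=H(k,\lceil4\pi E\rceil)$, and let $\Delta$ be the largest diameter. A patch covering a disc of radius $(H+1)\Delta$ has depth $H$. So the protoset tiles if and only if some patch covers such a disc.

At most $\pi(H+2)^2E$ tiles of a patch meet that disc. The existence of a covering patch is therefore a first-order sentence over the reals. This sentence has a bounded number of variables and polynomially many polynomials of bounded degree. Such sentences are decidable in polynomial time [20]. ∎

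## 6. Proof of Theorem 4

**The number of vertex stars is bounded.** Suppose that $\mathcal P_n$ satisfies the hypotheses and has at least $n$ vertex stars. For each $j$ and each $n\ge j$, choose a tiling by $\mathcal P_n$ with the $j$th star on its central tile. Take the limit over $n$ for each $j$, and then the disjoint union over $j$. This gives a limit tiling $\mathcal T$ with infinitely many vertex stars. Apply the construction of Section 5 to it.

Suppose that some fault is infinite or cyclic, or that the finite faults have unboundedly many edges. Each span has at most $d$ members. So for almost all $n$, the slit diagram over $\mathcal P_n$ has arbitrarily long tip-free paths that follow one pattern from $\Phi$.

By Proposition 9, these paths occur in the skeleta of tilings by $\mathcal P_n$. Move them by isometries so that they exhaust one bi-infinite path, and take a convergent subsequence of the tilings [14, §3.8]. The limit is a tiling whose skeleton contains the whole path. By the last clause of (S2), this path is an $m$-fault for almost all $n$. This contradicts the hypothesis.

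So all faults are finite and have boundedly many edges. Each endpoint of an edge is the end of a span in its fault, and hence is a sector on one of the banks. Its distance along the fault from the start is thus a sum of boundedly many span lengths. Therefore the edges of $\mathcal T$ have only finitely many lengths.

The position of a vertex on a tile is a sum of at most $d$ edge lengths. Hence $\mathcal T$ has only finitely many vertex stars, a contradiction.

**There are finitely many classes.** Discard repeated prototiles and those that occur in no tiling. Let $S$ be the set of prototile boundary points that occur in vertex stars. Its size is bounded. Record the following finite data:

- the cyclic order of $S$ on each prototile, and the action of that prototile's rotation group on it;
- the pairs of boundary arcs with endpoints in $S$ that coincide in some tiling;
- the vertex stars.

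Up to isomorphism there are finitely many such records.

Suppose $\mathcal P$ and $\mathcal P'$ have isomorphic records. Given a tiling by $\mathcal P$, glue the corresponding prototiles of $\mathcal P'$ in the same combinatorial way. Matched arcs are congruent, and the angles at each vertex sum to $2\pi$. The result is a simply connected flat surface. By Lemma 8 it is the plane, tiled by $\mathcal P'$.

This construction is reversible. In both tilings, the orientation-preserving symmetries are exactly the automorphisms of the oriented cell complex that preserve the labels from $S$, up to the rotation groups of the prototiles. Hence $\mathcal P$ and $\mathcal P'$ are combinatorially equivalent. ∎
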